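\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}

\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\db}{\bar\partial}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\STR}{STR}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dfc}{def}

\begin{document}

\title{Chern--Simons perturbation theory, equivariant configuration spaces and Seifert manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
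Witten's conjecture says that the large level expansion of the quantum invariant of a $3$-manifold is given by Feynman integrals around flat connections. For a Seifert manifold it predicts that the expansion around irreducible connections terminates, up to a framing factor (Rozansky), and is an integral of characteristic classes over the moduli space (Beasley--Witten). We prove these predictions for the Feynman integrals, to all orders, for every closed smooth component of the moduli space. As an application, the Axelrod--Singer series of each irreducible flat $SU(2)$-connection on a Brieskorn sphere agrees with the corresponding term of the quantum invariant. On the product of a surface with a circle the Feynman graphs sum to the Verlinde number. The proof uses a circle-equivariant propagator with zero modes and the equivariant Stokes theorem on configuration spaces.
\end{abstract}

\section{Introduction}\label{s-intro}

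Chern--Simons theory attaches two kinds of invariants to a closed $3$-manifold. The quantum invariants of Witten \cite{W} and Reshetikhin--Turaev \cite{RT} are numbers depending on a level. The perturbative invariants of Axelrod--Singer \cite{AS}, Kontsevich \cite{K} and Bott--Cattaneo \cite{BC} are power series depending on a flat connection, whose coefficients are integrals over configuration spaces. Witten's conjecture says that the latter give the asymptotic expansion of the former. The leading term has been tested in many examples, beginning with \cite{FG}. The higher terms involve a propagator which is not known explicitly. As far as we know, they have not been evaluated to all orders and compared with the quantum invariant at any irreducible connection on a homology sphere.

We solve this problem for Seifert manifolds, where the expected answer is very precise. Rozansky \cite{R1,R2} found that the contribution of the irreducible connections to the quantum invariant has only finitely many terms, apart from an exponential factor; see also \cite{LR,H}. Beasley and Witten \cite{BW} obtained a cohomological formula for this contribution by formal localization of the path integral, and \cite{Ka,BT} give other formal derivations. None of these works evaluates the Feynman integrals. Our main result, Theorem \ref{t-main}, sums them around any closed smooth component of the moduli space of irreducible flat connections. For circle bundles the sum is the Beasley--Witten formula, and each exceptional fibre adds an explicit factor.

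The method comes from the paper of Cattaneo and Felder \cite{CF} on cyclic chains. For the Poisson sigma model on a rotating disk, they replace the de Rham differential by the Cartan differential and use a propagator whose equivariant differential represents the zero modes. Their identities then follow from an equivariant Stokes theorem. We do the same for the circle action on a Seifert manifold. Here the action has no fixed points, and this has two effects. The equivariant parameter makes the integral over the zero modes Gaussian, and the Stokes theorem then evaluates all graphs with at least two loops. The remaining one-loop term is computed by the index theorem for families.

Isolated connections are the first application: all terms beyond two loops vanish, and the two-loop term is given by Dedekind sums. This proves Witten's conjecture at the irreducible connections of Brieskorn spheres. The second application is a derivation of the Verlinde numbers from Feynman graphs. These are the two cases in which we carry out the comparison with the quantum theory. Reducible connections and singular moduli spaces are not treated.

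\subsection*{Notations and conventions}

Throughout, $M$ is a closed connected oriented Riemannian $3$-manifold and $C_n(M)$ is its compactified configuration space of $n$ points \cite{AS}. The Lie algebra $\g$ is compact and simple, with dual Coxeter number $h^\vee$ and basic inner product $\pair{\ }{\ }$, equal to $-\tr$ for $\mathfrak{su}(n)$. In an orthonormal basis,
\[
\nu:=\sum\pair{[e_i,e_j]}{e_k}^2=2h^\vee\dim\g .
\]
A Lie algebra valued form also denotes its adjoint action. Commutators are graded. In fibre integrals the fibre directions come first. The sign $\equiv$ means equality modulo exact forms on the parameter space.

\section{Collective coordinates and the circle action}\label{s-motiv}

This section explains the mechanism informally. Nothing in it is used in the proofs.

Suppose that the flat connections form a manifold $\M$. A fluctuation $a$ around a point of $\M$ has zero modes in $H^1\oplus H^2$. Those in $H^1$ move the base point, so one sets them to zero and integrates over $\M$ instead. Those in $H^2$ are odd variables $\xi$, and their Berezin integral produces the Jacobian of this change of variables. In Batalin--Vilkovisky language one integrates over the Lagrangian $\Lambda=\im d^*\oplus H^2$. As $\Lambda$ varies over $\M$, the integral is a differential form on $\M$ \cite{Ax,MS,MW}.

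Let a circle act, with generator $v$, and replace $d$ by $d-u\iota_v$ as in \cite{CF}; see \cite{BCQZ} for the general formalism. The variable $u$ has degree two, so the top degree form on $\M$ does not change. On a Seifert manifold, however, $\iota_v$ maps $H^2$ isomorphically onto $H^1$. For $u\neq0$ the quadratic part of the action is therefore nondegenerate on all of $\Lambda$, and the integral has a second loop expansion, with no zero modes. Its integrands with two or more loops are equivariantly closed. In the absence of fixed points they are exact, and only boundary terms survive.

\section{Perturbative Chern--Simons invariants}\label{s-review}

We recall the definition of the perturbative series and the conjectures about it.

\subsection{Families of flat connections}

A \emph{regular family} consists of a closed connected manifold $\M$, a bundle $E$ of Lie algebras with fibre $\g$ over $\M\times M$, and a connection $D=d+\nabla$ on $E$ preserving the bracket. Here $d$ differentiates along $M$ and $\nabla$ along $\M$. Let $F$ be the curvature and $\psi$ its component of bidegree $(1,1)$. We require that, at each point of $\M$,
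\begin{enumerate}
\item $d^2=0$ and $H^0(M;E)=0$;
\item $\psi$ induces an isomorphism $T\M\to H^1(M;E)$.
\end{enumerate}
A closed Morse--Bott component of the moduli space of irreducible flat $SU(n)$-connections carries such a family. An acyclic connection is the case in which $\M$ is a point.

Let $H^i$ be the bundle of harmonic $i$-forms, $P_i$ the orthogonal projection onto it, and $P=P_1+P_2$. The propagator $K=d^*(\Delta+P)^{-1}$ satisfies
\[
[d,K]=1-P,\qquad K^2=KP=PK=0 .
\]
We put $\Lambda=\im K\oplus H^2$. The kernel of $K$ is a smooth $2$-form $\omega$ on $C_2(M)$. On the boundary, which is the sphere bundle of $TM$, it equals $\eta+\rho$. Here $\eta$ is the global angular form of the Levi-Civita connection, times the identity of $E$, and $\rho$ is pulled back from $M$ (Lemma \ref{l-AS}).

\subsection{Feynman rules}\label{ss-rules}

The action is
\begin{equation}\label{e-action}
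S(a)=\int_M\pair Fa+\tfrac12\pair a{Da}+\tfrac16\pair a{[a,a]},\qquad a\in\Lambda .
\end{equation}
Write $a=\xi+b$ with $b\in\im K$, where $\xi\in H^2$ has coordinates of degree $-1$. Let $W(\xi)$ be the sum of the connected Feynman graphs for the integral of $e^{S/\hbar}$ over $b$, with Gaussian part $\frac12\int\pair b{db}$. Thus edges carry $-K$ and legs carry $\xi$. The vertices of valence one, two and three carry $F$, $\nabla$ and the bracket. A graph $\Gamma$ with $\ell$ loops has the factor $\hbar^{\ell-1}/|\mathrm{Aut}\,\Gamma|$, and signs are those of Gaussian integration on a super vector space.

Since $K$ vanishes on $\Lambda$, we have $K\nabla K=K[\nabla,K]$. So a bivalent vertex differentiates the kernel of an adjacent edge along $\M$, and amplitudes are fibre integrals of smooth forms on $\M\times C_n(M)$. An edge from a vertex to itself contributes $\rho$. A cycle consisting only of bivalent vertices has amplitude zero, as its operator lowers the form degree on $M$. Lemma \ref{l-diag} shows that the choice of the adjacent edge does not matter.

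The square root $\sqrt\tau$ of the Reidemeister torsion is a density on $\M$. We normalize the Berezin integral by
\begin{equation}\label{e-berezin}
\int\mathcal D\xi\,\exp\Big(\hbar^{-1}\int_M\pair\psi\xi\Big)=\sqrt\tau .
\end{equation}

\subsection{The anomaly}\label{ss-anomaly}

Consider a connected trivalent graph, and the face of the configuration space where all its vertices collapse. The fibre integral over this face of the product of the forms $\eta$ makes sense for any oriented Euclidean bundle of rank three with connection. It is a universal multiple of the Pontryagin form $p_1$. Adding these multiples according to the Feynman rules gives a series $\beta(\hbar)$, which depends only on $\g$.

For a metric connection $\vartheta$ on $TM$, put $\dfc(\vartheta)=\int_Xp_1-3\sign(X)$. Here $\partial X=M$, and $p_1$ is computed from a connection on $TX$ which is the product extension of $\vartheta$ near $M$. With $\vartheta_{LC}$ the Levi-Civita connection, the perturbative series in the canonical $2$-framing is
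\begin{equation}\label{e-Z}
Z(\M)=e^{-\beta(\hbar)\dfc(\vartheta_{LC})}\int_\M\int\mathcal D\xi\;e^{W(\xi)}=\int_\M\sqrt\tau+O(\hbar).
\end{equation}
If $\M$ is a point, this is the Axelrod--Singer series, which is independent of the metric \cite{AS}. In general it is the expansion in collective coordinates; compare \cite{Ax,CM,MW}. Mnev and Wernli \cite{MW} prove metric independence for their version of it. We take \eqref{e-Z} as the definition and do not use their result.

The theta graph contributes $\frac{\nu\hbar}{12}\int_{S^2}\eta^3=\frac{\nu\hbar}{48}p_1$ to the anomaly. Khoroshkin and Willwacher \cite{KW} assemble the $SO(3)$-equivariant integrals over configurations in $\R^3$ into a Maurer--Cartan element of the graph complex. They prove that it is gauge equivalent to an explicit series of graphs with two vertices. The coefficient of $p_1$ is thus $\frac1{48}$ times the theta graph, modulo the Jacobi relation, and
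\begin{equation}\label{e-beta}
\beta(\hbar)=\nu\hbar/48 .
\end{equation}
We use \eqref{e-beta} only in Section \ref{ss-cor}.

\subsection{The conjectures of Witten, Rozansky and Beasley--Witten}

Let $r$ be the level plus $h^\vee$, and set $\hbar=2\pi i/r$.

\begin{conjecture}[\cite{W,AS}]\label{c-W}
A regular component $\M$ of the moduli space contributes
\[
\mathrm{const}\cdot e^{2\pi ir\,\mathrm{cs}(\M)}\,r^{\dim\M/2}\,Z(\M)
\]
to the expansion of the quantum invariant as $r\to\infty$, where $\mathrm{cs}$ is the classical Chern--Simons invariant.
\end{conjecture}

The constant is a one-loop quantity involving a spectral flow and does not concern us. Combined with Conjecture \ref{c-W}, the calculations of \cite{R1,R2,BW} become a statement about configuration space integrals.

\begin{conjecture}\label{c-BW}
On a Seifert manifold, $Z(\M)$ is a polynomial in $\hbar$ times the exponential of a multiple of $\hbar$. On a circle bundle the polynomial is given by the integral in \eqref{e-BW} below.
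\end{conjecture}

\section{A localization formula for Seifert manifolds}\label{s-results}

\subsection{The main result}

Let $S^1=\R/\Z$ act on $M$ effectively and without fixed points, with generator $v$. The quotient $\Sigma$ is an oriented orbifold. Let $O_1,\dots,O_N$ be the exceptional orbits, $O$ an ordinary orbit, and $\chi$ the Euler characteristic of $\Sigma$ with its cone points removed. Choose an invariant $1$-form $\kappa$ with $\kappa(v)=1$ and any metric $g_\Sigma$ on $\Sigma$. We give $M$ the metric $\kappa^2+g_\Sigma$.

Let $\vartheta_0$ be the connection on $TM=\R v\oplus T\Sigma$ pulled back from $\Sigma$. We set
\[
e=\int_M\kappa\,d\kappa,\qquad\varphi=\dfc(\vartheta_0).
\]
The number $\varphi/3$ is the adiabatic limit of the eta invariant, computed in \cite{O}. In terms of Seifert invariants $(p_j,q_j)$, with the sign convention $e\in\sum q_j/p_j+\Z$, and Dedekind sums,
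\begin{equation}\label{e-phi}
\varphi=3\sign(e)-e+12\sum_js(q_j,p_j).
\end{equation}

Consider a regular family in which $O$ has trivial holonomy on $E$. For irreducible $SU(n)$-connections this is automatic, because $O$ is central in $\pi_1M$. The circle then acts on $E$ by parallel transport. We take $D$ to be invariant, that is, $\iota_vF=0$. This can be arranged by averaging $\nabla$, and it holds for the usual choice $d^*\psi=0$. Define
\[
\Omega=\tfrac12\int_M\kappa\,\pair FF,\qquad\Theta=\tfrac12\pair FF\big|_{\M\times\{x\}}\quad(x\in M).
\]
The $2$-form $\Omega$ is the Atiyah--Bott symplectic form, and we write $\dim\M=2m$. By the computation of Charles and Jeffrey \cite{CJ}, which involves only the adjoint local system,
\begin{equation}\label{e-c}
\sqrt\tau=c\,\Omega^m/m!
\end{equation}
for a constant $c>0$. We orient $\M$ by $\Omega^m$.

Let $O'$ be an orbit of length $l$, and $x\in O'$. Let $h$ be the holonomy of $O'$ at $x$, and $R$ the curvature of $E|_{\M\times\{x\}}$. They commute, and we define the characteristic classes
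\[
J(O')=\det_{\ker(1-h)}\frac{\sinh(lR/2)}{lR/2}\ \det_{\im(1-h)}\frac{e^{lR/2}-he^{-lR/2}}{1-h},\qquad
\mathsf A=\Big(J(O)^\chi\prod_{j=1}^NJ(O_j)\Big)^{1/2}.
\]
Both have constant term $1$.

\begin{theorem}\label{t-main}
For every regular family on a Seifert manifold as above,
\[
Z(\M)=c\,\hbar^m\,e^{-\beta(\hbar)\varphi}\int_\M\exp\Big(\frac{\Omega+e\,\Theta}\hbar\Big)\,\mathsf A .
\]
If $\M$ is a point, the assumption on the holonomy of $O$ is not needed.
\end{theorem}

The proof is completed in Section \ref{ss-proof}. We first draw some consequences.

\subsection{Quantum invariants}\label{ss-cor}

\begin{corollary}\label{c-acyclic}
The Axelrod--Singer series of any acyclic flat connection on a Seifert manifold is
\[
\sqrt\tau\,\exp\Big(-\frac{i\pi h^\vee\dim\g}{12\,r}\,\varphi\Big).
\]
In particular Conjecture \ref{c-W} holds for all irreducible flat $SU(2)$-connections on all Brieskorn homology spheres $\Sigma(p_1,p_2,p_3)$.
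\end{corollary}

\begin{proof}
The formula is the case $m=0$ of the theorem, together with \eqref{e-beta}. On a Brieskorn sphere every irreducible flat $SU(2)$-connection is acyclic \cite{FS}. By \cite{LR,H}, the expansion of the quantum invariant is the series of the trivial connection plus
\[
e^{-i\pi\varphi/2r}\sum_Ac_A\,e^{2\pi ir\,\mathrm{cs}(A)} .
\]
The sum runs over the irreducible connections, $\varphi$ is given by \eqref{e-phi}, and the $c_A$ do not depend on $r$. Since $h^\vee\dim\g=6$, the two exponentials agree.
\end{proof}

\begin{corollary}
Conjecture \ref{c-BW} holds for the families of Theorem \ref{t-main}. The series $e^{\nu\varphi\hbar/48}Z(\M)$ is a polynomial of degree at most $m$, and on a circle bundle
\begin{equation}\label{e-BW}
\Big(\frac r{4\pi^2}\Big)^mZ(\M)=c\,e^{-\nu\varphi\hbar/48}\int_\M\hat A(\M)\,\exp\Big(\frac{r\,\Omega}{4\pi^2}+\frac{i\,r\,e\,\Theta}{8\pi^3}\Big).
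\end{equation}
\end{corollary}

\begin{proof}
The first claim is immediate. On a circle bundle, $T\M=H^1(\Sigma;E)$ equals $-\chi\,E|_{\M\times\{x\}}$ in $K$-theory, as one sees from the cellular cochains of $\Sigma$. Multiply the forms of degree $2j$ by $(-2\pi i)^{-j}$ and the integral by $(-2\pi i)^m$. Then $\mathsf A$ becomes $\hat A(\M)$, and we obtain \eqref{e-BW}.
\end{proof}

For example, let $M=\Sigma\times S^1$, with $\Sigma$ of genus at least two. Let $\M$ be the moduli space of stable bundles of rank $n$ on $\Sigma$ with a fixed determinant of degree prime to $n$. Then $e=\varphi=0$, and $\pm\Omega/4\pi^2$ represents the ample generator $\mathcal L$ of the Picard group. Since $c_1(\M)=2n\,c_1(\mathcal L)$, the integral in \eqref{e-BW} is the Riemann--Roch number of $\mathcal L^{r-n}$. This is the Verlinde number at level $r-n$.

\section{Equivariant Feynman graph expansion}\label{s-graphs}

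In this section we rewrite $Z(\M)$ as a loop expansion without zero modes. We write
\[
\iota=\iota_v,\qquad L=[D,\iota],\qquad d_u=d-u\iota,\qquad D_u=D-u\iota ,
\]
so that $D_u^2=F-uL$. The same symbols are used for scalar forms, and on configuration spaces with the diagonal action. Let $\eta_u$ be the equivariant extension of $\eta$, obtained by the Chern--Weil construction from the $SO(3)$-equivariant area form of $S^2$. It is equivariantly closed and odd under the antipodal map. Let $p_1(u)$ be the equivariant Pontryagin form.

\subsection{Kernels on configuration spaces}

This subsection applies to any Killing field $v$, including $v=0$. The first two lemmas go back to \cite{AS} and \cite{K,BC}.

\begin{lemma}\label{l-AS}
The kernel $\omega$ of $K$ is smooth on $\M\times C_2(M)$, with boundary value $\eta+\rho$.
\end{lemma}

\begin{proof}
Write $y=\exp_xz$. By the Hadamard construction, which is local and smooth in parameters, the kernel of $(\Delta+P)^{-1}$ is $(4\pi|z|)^{-1}U$ plus a smooth kernel. Here $U$ is smooth and equals parallel transport up to $O(|z|^2)$. Hence $\omega$ is the sum of two forms. The first is $(8\pi|z|^3)^{-1}\det(z,\nabla^{LC}z,\nabla^{LC}z)$ times parallel transport in $E$. The second is a form on $M\times M$ whose coefficients are smooth functions on $C_2(M)$. Both are smooth on $C_2(M)$, and on the boundary $\omega-\eta$ is horizontal over $M$. Its differential is horizontal too, because $d\omega$ is, up to sign, the smooth kernel of $P$. So $\omega-\eta$ comes from $M$.
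\end{proof}

\begin{lemma}\label{l-vanish}
Let $\gamma$ be a graph with $n\geq2$ vertices of valence at most three and no edge from a vertex to itself. Integrate the product of the forms $\eta_u$ of its edges over the configurations in $T_xM$ modulo translations and dilations. The result is $1$ if $\gamma$ is a single edge. If $\gamma$ is trivalent, it is the universal multiple of $p_1(u)$ described in Section \ref{ss-anomaly}. In all other cases it is zero.
\end{lemma}

\begin{proof}
For $n=2$, even powers of $\eta_u$ integrate to zero by the antipodal symmetry. Let $n\geq3$. If a vertex has at most one neighbour, the integrand is pulled back from a bundle with fibres of smaller dimension. If a bivalent vertex $x$ has distinct neighbours $y$ and $z$, the equivariant involution $x\mapsto y+z-x$ preserves the integrand and reverses the orientation. For trivalent $\gamma$ the integral is the Chern--Weil image of an invariant quadratic polynomial on $\mathfrak{so}(3)$.
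\end{proof}

We also need the canonical trace of Kontsevich and Vishik \cite{KV}. A classical pseudodifferential operator of integer order is of \emph{odd class} if the homogeneous terms of its symbol satisfy $\sigma_j(x,-\zeta)=(-1)^j\sigma_j(x,\zeta)$. These operators form an algebra, which contains the differential operators and the inverses of its invertible elliptic elements. In odd dimension the following facts hold.
\begin{enumerate}
\item[(a)] The algebra has a canonical supertrace $\STR$. It vanishes on graded commutators and on differential operators, and it is the usual supertrace on smoothing operators.
\item[(b)] For an operator of negative order, the kernel is the sum of a smooth part and a part with an expansion $\sum k_j(x,z)$ near the diagonal. Here $k_j$ is homogeneous of degree $j$ in $z$, and $k_j(x,-z)=(-1)^{j+1}k_j(x,z)$. We call the pullback of the smooth part to the diagonal the \emph{diagonal value}. Its traced integral over $M$ is $\STR$, with the same sign as for smooth kernels.
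\item[(c)] Let $\cH$ be of odd class and order two, with positive scalar principal symbol and positive spectrum. For $X$ of odd class, $\str(X\cH^{-z})$ is regular at $z=0$, with value $\STR X$.
\end{enumerate}
Let $\A$ be the algebra of forms on $\M$ with values in odd class operators on $\Omega(M;E)$ that commute with $L$. The facts above extend to $\A$, and $\STR[\nabla,X]$ is the differential of $\STR X$.

An element of $\A$ of negative order is \emph{admissible} if its kernel is smooth on $\M\times C_2(M)$, with boundary value $\eta_uf+f'$ for some forms $f,f'$ on $\M\times M$. If $k$ is admissible, the Stokes theorem gives
\begin{equation}\label{e-comm}
[D_u,k]=f+k' ,
\end{equation}
where $f$ acts by multiplication, and $k'$ is the admissible operator obtained by differentiating the kernel on $C_2(M)$. A \emph{word of length $n\geq1$} is a product of $n$ admissible operators and of multiplications by invariant forms.

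\begin{lemma}\label{l-diag}
The diagonal value of an admissible operator is $f'$. The diagonal value of a word of length $n\geq2$ is obtained by identifying the two ends of the word and integrating the product of the kernels along $C_n(M)\to M$.
\end{lemma}

\begin{proof}
Write $z=t\theta$ with $|\theta|=1$. Multiply the kernel of the word by $\eta_u$, integrate over the spheres $t=\epsilon$, and let $\epsilon\to0$. We compute the limit in two ways.

For $n=1$ it is $f'$. For $n\geq2$ the kernel is a fibre integral along $C_{n+1}(M)\to C_2(M)$. Pair with a test form on $M$ and apply the Stokes theorem to the region $t\leq\epsilon$ of $C_{n+1}(M)$. This shows that the limit exists and is the sum over the faces on which the two ends collide. If other points collide with them, Lemma \ref{l-vanish} gives zero, since all valences are at most two, counting the extra $\eta_u$. The remaining face gives the integral in the statement.

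Now use (b). The smooth part contributes the diagonal value. The singular part, as a Laurent series in $t$ with values in forms, is odd under $(t,\theta)\mapsto(-t,-\theta)$. So its term of order $\epsilon^0$ on $t=\epsilon$ is odd under the antipodal map. The product with $\eta_u$ is even, and integrates to zero because the antipodal map reverses the orientation of $S^2$.
\end{proof}

Consequently the amplitude of a graph whose edges carry sums of words depends only on the operators which these sums represent. For an edge with distinct ends this is Fubini's theorem, and for the other edges it is the lemma. Moreover, one-loop amplitudes are canonical supertraces.

\subsection{The propagator}We return to Seifert manifolds. Since $H^0(\Sigma;E)=H^2(\Sigma;E)=0$, the Gysin sequence shows that $H^1$ consists of the pullbacks of harmonic forms on $\Sigma$. Applying the Hodge star gives $H^2=\kappa H^1$. As $\iota$ is adjoint to multiplication by $\kappa$, it commutes with $P$. Put
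\[
K_u=K+uK\iota K,\qquad Y=-u^{-1}\kappa P_1,\qquad G=K_u+Y .
\]

\begin{lemma}\label{l-prop}
\begin{enumerate}
\item[(i)] $[d_u,K_u]=1-P$ and $[d_u,Y]=P$.
\item[(ii)] $[d_u,G]=1$ and $\im G=\ker G=\Lambda$.
\item[(iii)] $K_u$ and $G$ are admissible, with $f=1$. Their commutators with $\nabla$ are admissible, with $f=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $[d,K\iota K]=(1-P)\iota K-KLK+K\iota(1-P)=[\iota,K]$, and $[\iota,K\iota K]=0$ for degree reasons. Also $[d,Y]=0$ and $[\iota,\kappa P_1]=P$. This proves (i) and the identity in (ii). The operator $G$ takes values in $\Lambda$ and vanishes on $\Lambda$, and the identity gives $\ker G\subset\im G$.

The kernel of $K\iota K$ is a $0$-form $\omega_0$, and (i) says that $d\omega_0=\iota\omega$ off the diagonal. The right side is smooth on $C_2(M)$, so $\omega_0$ is smooth there too. Write $\eta_u=\eta+u\eta_0$. On the boundary, $d(\omega_0-\eta_0)=\iota\rho$ is horizontal. Hence $\omega_0-\eta_0$ is constant on the spheres. Finally, $Y$ is smoothing and $\eta_u$ is independent of the point of $\M$.
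\end{proof}

Property (i) is the counterpart of the equation for the propagator on the disk in \cite{CF}.

\subsection{Integration over the zero modes}

Define an invariant form $a\in\Lambda$ by
\[
a=-G\big(F+\nabla a+\tfrac12[a,a]\big).
\]
The iteration terminates, because $F$ and $\nabla$ have positive degree on $\M$. Put $Q=D_u+a$. The operator $[Q,G]=1+[\nabla+a,G]$ is unipotent.

The equivariant curvature $F_a=F+D_ua+\frac12[a,a]$ satisfies $GF_a=0$ by construction, and $QF_a=0$ by the Bianchi identity. Thus $[Q,G]F_a=0$, and
\begin{equation}\label{e-flat}
F_a=0,\qquad Q^2=-uL .
\end{equation}
It follows that $[Q,G]$ commutes with $Q$. Therefore
\begin{equation}\label{e-GQ}
G_Q:=G\,[Q,G]^{-1}\quad\text{satisfies}\quad[Q,G_Q]=1 .
\end{equation}
Note that $G_Q$ is $G$ plus a finite sum of words of length at least two.

Let $W_0$ be the value at $a$ of the action \eqref{e-action} with $D$ replaced by $D_u$. Let $\Pi\in\A$ be a projector onto $\Lambda$, for instance $Kd+P_2$. Since $G\Pi=0$, the operator $GQ\Pi$ lies in $\A$. It is a unipotent endomorphism of $\Lambda$, and we put
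\[
W_1=\tfrac12\STR\log(GQ\Pi),
\]
with the logarithm taken in $\Pi\A\Pi$. By (a), the choice of $\Pi$ does not matter. Finally, let $W_{\geq2}$ be the Feynman sum over connected trivalent graphs with propagator $G_Q$.

\begin{proposition}\label{p-resum}
For every number $u\neq0$,
\[
\int_\M\int\mathcal D\xi\;e^{W(\xi)}=c\,(u\hbar)^m\int_\M\exp\big(\hbar^{-1}W_0+W_1+W_{\geq2}\big).
\]
\end{proposition}

\begin{proof}
In the Feynman rules, replace $K$ by $K_u$ and add to the exponent the term $\hbar^{-1}q(\xi)$, where $q(\xi)=-\frac u2\int_M\pair\xi{\iota\xi}$. The new exponent is polynomial in $u$ and has total degree zero if $u$ has degree two. So a monomial with $j$ coordinates of $\xi$ and the factor $u^i$ has degree $j-2i$ on $\M$. The two integrations select $j=2m=j-2i$. Hence the integral is unchanged.

For $u\neq0$ the form $q$ is nondegenerate, and its propagator is $Y$. Completing the square gives
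\[
\int\mathcal D\xi\,\exp\Big(\hbar^{-1}q(\xi)+\hbar^{-1}\int_M\pair\psi\xi\Big)=e^{\Omega/u\hbar}\int\mathcal D\xi\,e^{q(\xi)/\hbar}.
\]
Comparing top degrees with \eqref{e-berezin} and \eqref{e-c}, we find that the last integral is $c\,(u\hbar)^m$. By Wick's theorem, the Berezin integral joins the legs in pairs by edges carrying $-Y$. It is therefore $c\,(u\hbar)^m$ times the exponential of the sum of the connected graphs without legs and with propagator $K_u+Y=G$.

We sort these graphs by the number of loops. Rooted trees sum to $a$, and trees sum to the critical value $W_0$. Summing over the trees attached to any other graph leaves bivalent vertices $\nabla+a$. The cycles give
\[
\sum_{j\geq1}\frac{(-1)^{j-1}}{2j}\STR\big(G(\nabla+a)\Pi\big)^j=W_1 .
\]
Indeed, a term containing $Y$ has finite rank, a term containing $a$ is the corresponding amplitude by Lemma \ref{l-diag}, and the other terms lower the form degree on $M$. In the remaining graphs, each chain of bivalent vertices sums to $G-G(\nabla+a)G+\cdots=G_Q$.
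\end{proof}

From now on $u$ is a fixed nonzero number. We shall use repeatedly the invariant form
\begin{equation}\label{e-lambda}
\lambda=\frac\kappa{d\kappa-u},\qquad D_u\lambda=1,\qquad\lambda^2=0 .
\end{equation}

\section{The one-loop term}\label{s-oneloop}

Let $\mathsf A_u$ be the class $\mathsf A$ with $R$ replaced by $R/u$.

\begin{proposition}\label{p-oneloop}
The form $W_1$ is closed, and $e^{W_1}\equiv\mathsf A_u$.
\end{proposition}

We deform both $Q$ and $\Lambda$ until the determinant can be computed on each Fourier mode. All bundles are complexified in this section.

\subsection{Homotopy invariance}

We allow the parameter space to be $\M$ or $\M\times[0,1]$. Let $Q=D_u+a$ satisfy \eqref{e-flat}, where $a$ is any odd invariant form of positive degree in the parameters. A \emph{gauge} is an odd element $\delta\in\A$, of degree zero in the parameters, such that $\delta^2=0$ and $[d_u,\delta]$ is invertible in $\A$.

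Given a gauge, $k=\delta\,[d_u,\delta]^{-1}$ satisfies $k^2=0$ and $[d_u,k]=1$. So $\Pi=kd_u$ is a projector onto $\Lambda_\delta=\ker\delta$, and $k$ inverts the map $d_u\colon\Lambda_\delta\to\Omega(M;E)/\Lambda_\delta$. We put
\[
T(Q,\delta)=\STR\log(kQ\Pi).
\]
This form depends only on $Q$ and $\Lambda_\delta$, and $2W_1=T(Q,G)$.

\begin{lemma}\label{l-closed}
The form $T(Q,\delta)$ is closed. In particular, its class on $\M$ is invariant under homotopies of $Q$ and $\delta$.
\end{lemma}

\begin{proof}
Put $Q_1=\Pi Q\Pi$, $Q_2=(1-\Pi)Q(1-\Pi)$ and $C=(1-\Pi)Q\Pi$. Since $Q^2$ commutes with $\Pi$, we have $CQ_1+Q_2C=0$. Hence $[Q_1,kC]=(Q_1k+kQ_2)C$, and the differential of $T$ is
\[
\STR\big((kC)^{-1}[Q_1,kC]\big)=\pm\STR\big(k^{-1}(Q_1k+kQ_2)\big),\qquad k^{-1}=(1-\Pi)d_u\Pi .
\]
This expression is linear in $Q$. The differential operator $Q-\nabla$ contributes its own canonical supertrace, which is zero. The term $\nabla$ contributes a $1$-form. On the other hand, $T$ is even and has no component of degree zero, so its differential has no component of degree one.
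\end{proof}

\subsection{A holomorphic gauge}

We first simplify $Q$. For any invariant connection with equivariant curvature $\mathcal F$, subtracting $\lambda\mathcal F$ gives a connection with zero equivariant curvature. This follows from \eqref{e-lambda} and the Bianchi identity. In particular $\alpha=-\lambda F$ satisfies \eqref{e-flat}. Join $a$ to $\alpha$ by a path that is constant near its ends, and apply the same correction over $\M\times[0,1]$. By Lemma \ref{l-closed}, we may then assume that $Q=D_u+\alpha$.

Next we deform the gauge. The metric makes $\Sigma$ a complex orbifold. Every form is uniquely $x+\kappa y$ with $x$ and $y$ horizontal, and horizontal forms have types $(p,q)$. Accordingly
\[
d=(\db+\kappa L)+(\partial+d\kappa\,\iota),
\]
where $\partial$ and $\db$ anticommute with $\kappa$ and $\iota$. The first bracket preserves $p$, and the second raises it by one. For $0\leq s\leq1$, multiply the second bracket by $s$ and call the result $d^{(s)}$. Put
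\[
\delta_s=(d^{(s)})^*+Y .
\]
For $s=0$ this is a holomorphic gauge of the kind used in \cite{GW}.

\begin{lemma}\label{l-gauge}
Each $\delta_s$ is a gauge, and $\ker\delta_1=\Lambda$. The operator $[d_u,\delta_0]$ has positive scalar principal symbol and positive spectrum.
\end{lemma}

\begin{proof}
The operator $d^{(s)}$ has square zero. Harmonic $1$-forms on $\Sigma$ split by type, so $d^{(s)}$ and its adjoint vanish on $\im P$. Hence $\delta_s^2=0$, and
\[
[d_u,\delta_s]=\Delta_s+P-u[\iota,(d^{(s)})^*],\qquad\Delta_s=[d,(d^{(s)})^*].
\]
The last term lowers the form degree, and it vanishes for $s=0$. The operator $\Delta_s$ commutes with $P$ and has the scalar principal symbol $|\zeta^{0,1}|^2+s|\zeta^{1,0}|^2+\zeta(v)^2$. It remains to show that $\Delta_s+P$ has positive spectrum.

For $s>0$, the operator $(d^{(s)})^*$ is the adjoint of $d$ for the inner product rescaled by $s^p$. So $\Delta_s$ is nonnegative, and its kernel is $\im P$ by Hodge theory. For $s=0$, it is triangular with respect to $p$, with diagonal blocks $[\db,\db^*]-L^2$. These are nonnegative. Their kernel consists of the forms $x+\kappa y$ with $x$ and $y$ harmonic on $\Sigma$, which is again $\im P$. Finally, $\ker\delta_1=\im\delta_1=\im d^*\oplus H^2$.
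\end{proof}

\subsection{Proof of Proposition \ref{p-oneloop}}

We have to compute $T=T(Q,\delta)$ for $Q=D_u+\alpha$ and $\delta=\delta_0=\db^*-L\iota+Y$. Put $\cH_0=[d_u,\delta]$ and $\cH_1=[Q,\delta]$. Both preserve $\Lambda_\delta$, and there $kQ=\cH_0^{-1}\cH_1$. Their difference has order at most one and positive degree on $\M$.

Interpolate linearly by $\cH_w$ and let $\zeta_w(z)=\str(\Pi\cH_w^{-z})$. Then
\[
\partial_w\zeta_w(z)=-z\str\big(\Pi(\cH_1-\cH_0)\cH_w^{-1-z}\big).
\]
Fact (c) applies to $\cH_w$, since its nilpotent part is of odd class and lower order. Integrating over $w$, we get $T=\zeta_0'(0)-\zeta_1'(0)$. Thus $T$ is the part of positive degree of
\begin{equation}\label{e-mellin}
-\frac\partial{\partial z}\Big|_{z=0}\frac1{\Gamma(z)}\int_0^\infty t^{z-1}\str\big(e^{-t\cH_1}|_{\Lambda_\delta}\big)\,dt .
\end{equation}

No operator here lowers $p$, and $\delta$ preserves it. So the supertrace is unchanged if we delete from $Q$ all terms that raise $p$. With $D''=\nabla+\db$, what remains is
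\[
Q=D''+\kappa\big(L+u^{-1}D''^2\big)-u\iota .
\]
We decompose the supertrace according to the eigenvalues $L=2\pi in$.

\emph{The mode $n=0$.} Here $\Lambda_\delta$ consists of the forms $x+\kappa y$ with $x\in\im\db^*$ and $y\in\im\db^*+H^1$. On such a form,
\[
(\cH_1-\cH_0)(x+\kappa y)=\delta\big(\nabla x+\kappa(u^{-1}D''^2x-\nabla y)\big).
\]
Let $V\subset\Lambda_\delta$ consist of the forms $\kappa y$ with $y$ of type $(p,0)$. The right side lies in $V$, and it vanishes if $x+\kappa y\in V$. Since $\cH_0$ preserves $V$, this mode contributes nothing in positive degree.

\emph{The modes $n\neq0$.} Here $Y=0$, and $\Lambda_\delta$ is the graph $y=L^{-1}\db^*x$ over the horizontal forms. In the coordinate $x$, the operator $\cH_1=\delta Q$ is
\[
[D'',\db^*]-\frac LuD''^2-L^2=\big(b\nabla+b\db+b^{-1}\db^*\big)^2-L^2,\qquad b^2=-L/u .
\]
The horizontal forms with $L=2\pi in$ are the forms on $\Sigma$ with values in an orbibundle $E_n$. Conjugating by $b^q$ and rescaling the forms on $\M$ turns the bracket into the superconnection $\nabla+\db+\db^*$. The supertrace of its heat operator is closed and represents the Chern character of the index bundle
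\[
I_n=\sum_{p,q}(-1)^{p+q}H^q(\Sigma;\Omega^p\otimes E_n).
\]
This is Bismut's theorem \cite{B}, \cite[Ch.~9]{BGV}, whose functional analytic proof applies unchanged to orbifolds. Writing $R$ for the curvature of $I_n$, the mode contributes the class
\begin{equation}\label{e-mode}
e^{tL^2}\tr_{I_n}\exp(tLR/u).
\end{equation}

To compute $I_n$, choose a meromorphic $1$-form on the Riemann surface underlying $\Sigma$, with simple zeros and poles and with a pole at each cone point. Multiplication by it identifies the sheaves of holomorphic sections of $E_n$ and $\Omega^1\otimes E_n$ away from these points. At a pole the second is a subsheaf of the first, and at a zero the first is a subsheaf of the second. The quotient at the point corresponding to an orbit $O'$ is the space $E_n(O')$ of sections of $E|_{O'}$ with $L=2\pi in$. The number of ordinary poles minus the number of zeros is $\chi$. Hence, in the $K$-theory of $\M$,
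\begin{equation}\label{e-index}
I_n=\chi\,E_n(O)+\sum_jE_n(O_j).
\end{equation}
If $O'$ has length $l$ and holonomy $h$, then $E_n(O')$ is the eigenspace $h=e^{-2\pi inl}$. In particular $I_n$ is periodic in $n$.

Now insert \eqref{e-mode} into \eqref{e-mellin}. In degree $2j>0$, the function to be differentiated is
\[
\frac{\Gamma(z+j)}{\Gamma(z)\,j!}\sum_{n\neq0}(-L^2)^{-z-j}\tr_{I_n}(LR/u)^j .
\]
The sum is holomorphic at $z=0$. For $j=1$ this is seen by pairing $n$ with $-n$, which gives periodic coefficients of mean zero. Since $\Gamma(z+j)/\Gamma(z)=(j-1)!\,z+O(z^2)$, we obtain
\[
T\equiv\sum_{n\neq0}\tr_{I_n}\log\Big(1+\frac R{2\pi inu}\Big),
\]
with symmetric summation. Consider the eigenspace $h=e^{-2\pi i\theta}$ of an orbit in \eqref{e-index}, and put $X=lR/2\pi iu$. The numbers $nl$ run through $\theta+\Z$, with zero omitted. Euler's product is $\sin\pi(\theta+X)/\sin\pi\theta$ if $\theta\notin\Z$, and $\sin(\pi X)/\pi X$ otherwise. These are the factors in the definition of $J$. Thus $e^T\equiv\mathsf A_u^2$, and $2W_1\equiv T$. \qed

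\section{The equivariant Stokes theorem}\label{s-stokes}

Let $C$ be a compact oriented manifold with corners with a circle action, and let $\bar\lambda$ be an odd invariant form on $C$ with $D_u\bar\lambda=1$. For an invariant form $\sigma$ on $\M\times C$ we have $\sigma=D_u(\bar\lambda\sigma)+\bar\lambda D_u\sigma$. A form in the image of $\iota$ has no component of top degree along $C$. Hence
\begin{equation}\label{e-stokes}
\int_C\sigma\equiv\int_{\partial C}\bar\lambda\,\sigma+\int_C\bar\lambda\,D_u\sigma .
\end{equation}
We apply this to $M$, to $C_n(M)$ and to $[0,1]\times M$.

\subsection{Trees}

\begin{lemma}\label{l-tree}
$W_0\equiv\Omega/u+e\,\Theta/u^2$.
\end{lemma}

\begin{proof}
The integrand $\sigma$ of $W_0$ is the transgression form between $D_u$ and $Q$. By \eqref{e-flat},
\[
D_u\sigma=\tfrac12\pair{F_a}{F_a}-\tfrac12\pair FF=-\tfrac12\pair FF .
\]
Apply \eqref{e-stokes} on $M$ with $\lambda=-\kappa/u-\kappa\,d\kappa/u^2$.
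\end{proof}

\subsection{Graphs with at least two loops}

\begin{lemma}\label{l-higher}
$W_{\geq2}\equiv\beta(\hbar)\int_M\lambda\,p_1(u)$.
\end{lemma}

\begin{proof}
Fix the number $V$ of trivalent vertices. For a connected trivalent graph $\Gamma$, expand the operator $G_Q$ on each edge into words. Each term is the integral of a smooth invariant form $\sigma$ over some $C_n(M)$, whose points are the vertices of $\Gamma$ and the junctions inside the words. Let $\kappa_i$ be the pullback of $\kappa$ from the $i$th vertex of $\Gamma$. We apply \eqref{e-stokes} with
\[
\bar\kappa=\frac1V\sum_{i=1}^V\kappa_i,\qquad\bar\lambda=\frac{\bar\kappa}{d\bar\kappa-u}.
\]

On a face where some points collapse, only the kernels joining two of these points depend on their relative position. Expand these kernels as $\eta_uf+f'$. By Lemma \ref{l-vanish}, two kinds of terms survive.

\emph{Terms of type I.} The forms $\eta_u$ make up a trivalent graph. Since $\Gamma$ is connected, this graph is all of $\Gamma$. There are then no junctions, so every edge carries $G$, for which $f=1$. On this face $\bar\lambda=\lambda$. The sum of these terms over all graphs is $\beta(\hbar)\int_M\lambda\,p_1(u)$.

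\emph{Terms of type II.} Two points collide, and one kernel between them is replaced by multiplication by its coefficient $f$. Any other kernel between them is replaced by its diagonal value $f'$.

We claim that the terms of type II cancel against the terms $\int\bar\lambda D_u\sigma$. By \eqref{e-comm} and the Leibniz rule, together they form the sum, over the edges of $\Gamma$, of the amplitudes with $\bar\lambda$ inserted and $G_Q$ replaced by $[D_u,G_Q]$ on that edge. Here a multiplication operator contracts an edge with distinct ends, and it has diagonal value zero on an edge with equal ends.

The cubic form at each vertex is invariant under the adjoint action, so we may replace $D_u$ by $Q=D_u+a$ in this sum. Words have integrable kernels. So \eqref{e-GQ} says that the multiplication part of $[Q,G_Q]$ is $1$, and that its words sum to the zero operator. By the remark after Lemma \ref{l-diag}, these words contribute nothing.

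We are left with a sum over trivalent graphs with one contracted edge. Fix the resulting graph, which has one vertex of valence four. It arises from the three ways of splitting this vertex. In all three, $\bar\kappa$ restricts to the same form, with weight $2/V$ at that vertex and $1/V$ at the others. The three terms therefore differ only in the Lie algebra tensor at that vertex. As in \cite{AS,K}, they cancel by the Jacobi identity.
\end{proof}

\subsection{Proof of Theorem \ref{t-main}}\label{ss-proof}

By Proposition \ref{p-oneloop} and Lemmas \ref{l-tree} and \ref{l-higher}, the exponent in Proposition \ref{p-resum} is closed. As $\M$ is a closed manifold, only its cohomology class matters. Taking $u=1$, we find
\[
Z(\M)=c\,\hbar^m\exp\Big(\beta(\hbar)\Big[\int_M\lambda\,p_1(u)-\dfc(\vartheta_{LC})\Big]\Big)\int_\M\exp\Big(\frac{\Omega+e\,\Theta}\hbar\Big)\,\mathsf A .
\]
It remains to identify the square bracket. Join $\vartheta_0$ to $\vartheta_{LC}$ through invariant metric connections, and apply \eqref{e-stokes} to the equivariant Pontryagin form on $[0,1]\times M$. This form is equivariantly closed. It vanishes on $\{0\}\times M$, since $\vartheta_0$ is pulled back from a $2$-dimensional orbifold. Therefore
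\[
\dfc(\vartheta_{LC})-\dfc(\vartheta_0)=\int_{[0,1]\times M}p_1=\int_M\lambda\,p_1(u),
\]
and the bracket equals $-\varphi$.

Suppose finally that $\M$ is a point. Then $P$, $F$, $a$, $W_0$ and $W_1$ all vanish, and Section \ref{s-oneloop} is not needed. Lemmas \ref{l-prop} and \ref{l-higher} use only that the flow of $v$ lifts to $E$ by parallel transport, and not that this lift is periodic. So the assumption on the holonomy of $O$ can be dropped. \qed

\end{document}
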